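# Adiabatic cooling beyond the dynamical transition: existence of the canyon phase in random graph coloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zdeborová and Krzakala predicted that slow simulated annealing still reaches the ground state energy of a random constraint satisfaction problem in a range of densities above the dynamical, or clustering, threshold. Their state following equations lose their solution for the relevant states, and the prediction was left open. We prove it for the $q$-coloring of sparse random graphs, for every $q\ge3$: in linear time, single-spin annealing from a random start reaches an arbitrarily small energy density at average degrees strictly above the dynamical threshold. We also prove that below the rigidity threshold all sufficiently cold equilibrium states above the Kauzmann temperature can be cooled to zero energy, and that the dynamical threshold lies strictly below the rigidity threshold for every $q\ge3$. No assumption on replica symmetry breaking is made.

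## Introduction

A slowly cooled mean field glass is expected to stay in equilibrium down to the dynamical temperature $T_d$, and then to be caught in one of many Gibbs states. Its final energy is the bottom of that state. In an optimization problem, this bottom decides whether annealing succeeds.

Zdeborová and Krzakala [1] developed a cavity method that follows a state in temperature. They called a state a *canyon* if its bottom is at the ground state energy, and a *valley* otherwise. They proposed that annealing succeeds up to a canyon/valley threshold $c_{cv}$, located between the dynamical threshold $c_d$ and the rigidity threshold $c_r$. The important part of this proposal is the strict inequality $c_{cv}>c_d$, which says that a glass transition need not stop annealing. They could not establish it, even within the cavity method. The states selected at $T_d$ become unstable on cooling, and the equations cease to have a nontrivial solution. The evidence for success above $c_d$ has remained numerical [2,3].

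Rigorous results have recently reached the dynamical threshold from below. Glauber dynamics for colorings of sparse random graphs mixes rapidly up to tree uniqueness [4]. Colorings can be sampled in the non-reconstruction regime [5], and annealing or Glauber dynamics has been analyzed in that regime for spin systems on random regular graphs [6] and for random $k$-SAT [7]. For $q=3$, a special-purpose algorithm works up to average degree $4.03$ [8], slightly above $c_d=4$. We know of no proof, for any $q$, that annealing succeeds above $c_d$.

Here we prove $c_{cv}>c_d$ for all $q\ge3$. Instead of solving for the state, we follow one number, the distance between the free energy of the dynamics and the paramagnetic free energy. While this deficit is small, most vertices can change color through a small rearrangement. This forces the energy to decay at an integrable rate in $1/T$, which in turn keeps the deficit small. The argument is unaffected by any splitting of the state.

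Several tools are borrowed. The use of free energy dissipation to obtain local Gibbs properties goes back to Holley, and was developed for tree-like graphs and slowly mixing chains in [9]. Rearrangements and their relation to rigidity come from Semerjian [10], and the comparison with a planted model from [11]. The non-backtracking estimate in Lemma 1(d) adapts known bounds for factors of i.i.d. processes [12]. The separation of reconstruction from rigidity was proved for large $q$, at zero temperature and with a quantitative gap, by Sly and Zhang [13].

Section I defines the model and states the results. Section II introduces the deficit. Sections III and IV follow it above and below $T_d$. Section V separates the two thresholds, and Sec. VI assembles the main theorem. Two technical proofs are in the appendices.

## I. Preliminaries

### A. The model and the annealing

Fix $q\ge3$ and $c>1$. The graph $G$ has $N$ vertices and $\lfloor cN/2\rfloor$ edges with independent uniform endpoints. The energy $\mathcal H(\sigma)$ of a coloring $\sigma\in\{1,\dots,q\}^N$ is its number of monochromatic edges. The Gibbs measure is $\pi_\beta=\mathrm e^{-\beta\mathcal H}/Z$. With $w=\mathrm e^{-\beta}$, the paramagnetic free entropy and energy are

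$$
\phi(\beta)=\ln q+\frac c2\ln\Big(1-\frac{1-w}{q}\Big),\qquad e_0(\beta)=-\phi'(\beta)=\frac{cw}{2(q-1+w)} .
$$

We say that $\beta$ is *above the Kauzmann temperature* if $\mathbb E\ln Z/N\to\phi(\beta)$.

An *annealing from $\beta_e$* starts from a sample of $\pi_{\beta_e}$. Each vertex is then updated at rate one by the heat-bath rule at inverse temperature $\beta(t)=\beta_e+\gamma t$. We always take $\beta_e$ above the Kauzmann temperature. The case $\beta_e=0$ is ordinary simulated annealing from a uniformly random coloring.

Let $e(t)=\mathbb E\,\mathcal H(\sigma_t)/N$. For any such quantity $X(t)$ we write

$$
X^+(\beta)=\limsup_{\gamma\to0}\ \limsup_{N\to\infty}\ X\big((\beta-\beta_e)/\gamma\big).
$$

This is the adiabatic limit of [1]. The number of updates is linear in $N$. We call the initial state a canyon if $e^+(\beta)\to0$ as $\beta\to\infty$.

### B. The dynamical and rigidity thresholds

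The local limit of $G$ is the Galton–Watson tree with Poisson($c$) offspring and root $o$. In the *broadcast process* on this tree, the root has a uniform color. Each child copies its parent with probability $w/(q-1+w)$, and otherwise takes one of the other colors uniformly. The second eigenvalue of this channel is $\lambda(\beta)=-(1-w)/(q-1+w)$.

Let $\eta^R$ be the law of the root color given the tree and the colors at distance $R$. Put $Q_R=\mathbb E\|\eta^R-\mathbf 1/q\|_2^2$. Reconstruction is possible if $Q_R\not\to0$. We have

$$
Q_R(c,\beta)\le Q_R(c',\beta')\quad\text{if }\beta\le\beta'\text{ and }c|\lambda(\beta)|\le c'|\lambda(\beta')|. \tag{1}
$$

Indeed, the channel at $\beta$ equals the channel at $\beta'$ with probability $\lambda(\beta)/\lambda(\beta')$, and is pure noise otherwise. Branches behind pure noise carry no information, and deleting branches only loses information.

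Following [14], the dynamical point $\beta_d(c)=1/T_d$ is the infimum of the $\beta$ at which reconstruction is possible. We set

$$
c_d=\inf\{c:\beta_d(c)<\infty\}.
$$

By (1), $c_d$ is at least the reconstruction threshold for proper colorings, and $T_d>0$ for every $c>c_d$. The Kesten–Stigum bound [15] gives reconstruction when $c\lambda^2>1$. Since $|\lambda|$ is strictly increasing, $c\lambda(\beta)^2<1$ for $\beta<\beta_d$.

The rigidity threshold $c_r$ is the smallest $c$ for which

$$
x=\big(1-\mathrm e^{-cx/(q-1)}\big)^{q-1} \tag{2}
$$

has a positive solution [10].

### C. Results

**Theorem 1 (the canyon phase).** *For every $q\ge3$ there is $\varepsilon_q>0$ with the following property. If $1<c<c_d+\varepsilon_q$, then annealing from a uniformly random coloring satisfies*

$$
e^+(\beta)\le\frac{1+c}{\beta}\qquad\text{for all large }\beta. \tag{3}
$$

*For $c_d<c<c_d+\varepsilon_q$, the same holds for annealing from an equilibrium configuration at $T_d$.*

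**Theorem 2 (cold states below rigidity are canyons).** *For every $c_1<c_r$ there is $\beta_1<\infty$ such that (3) holds whenever $1<c\le c_1$, $\beta_e\ge\beta_1$, and $\beta_e$ is above the Kauzmann temperature.*

**Theorem 3.** *For every $q\ge3$, $c_d<c_r$.*

Since $G$ is simple with probability bounded away from zero, the vanishing of the energy also holds on the uniform simple graph.

## II. The free energy deficit

### A. The balance equation

Let $\mu$ be the law of $\sigma_t$ given $G$, and $\operatorname{Ent}(\mu)$ its Shannon entropy. The *deficit* is

$$
D(t)=\phi(\beta)-\frac1N\mathbb E\operatorname{Ent}(\mu)+\beta e(t),\qquad\beta=\beta(t). \tag{4}
$$

At $t=0$ it equals $\phi(\beta_e)-\mathbb E\ln Z/N$, so $D^+(\beta_e)=0$.

Let $P_i$ be the heat-bath update of vertex $i$. The function $\ln(P_i\mu/\pi_\beta)$ does not depend on $\sigma_i$. Differentiating (4) therefore gives

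$$
\frac{dD}{dt}=-I+\gamma\,(e-e_0),\qquad
I=\frac1N\sum_i\mathbb E\big[\mathrm{KL}(\mu\|P_i\mu)+\mathrm{KL}(P_i\mu\|\mu)\big]. \tag{5}
$$

For small $\gamma$, the deficit can grow only when the entropy production $I$ is small. We next describe the system at such times.

### B. Limit states

Root the colored graph at a uniform vertex. For each $k$, take a rate $\gamma_k$, a sequence of sizes $N\to\infty$, and times converging to some $t_k$, along which $I\le1/k$ and $D\le D_*$. Let $\nu_k$ be the local limit. If $\beta_e+\gamma_kt_k\to\beta$, we call any limit point of the $\nu_k$ a *limit state at $\beta$ with deficit at most $D_*$*. Limit points exist because the underlying tree is always Poisson Galton–Watson.

A limit state obeys the mass transport principle [16]: the expected mass sent from the root equals the expected mass it receives. A *vertex set* $S$ will mean a set defined by a measurable property of the colored tree seen from a vertex. We write $\mathbb P(S)=\mathbb P(o\in S)$, $d$ for the degree of $o$, and $\deg_S$ for its number of neighbors in $S$.

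For $h\in\mathbb R^q$ with zero sum, let $|h|=\max_ah_a-\min_ah_a$. A *covariant field* $g$ assigns such a vector to each directed edge, in a bounded and measurable way, so that permuting the colors permutes the coordinates. Put $\|g\|^2=\mathbb E\sum_{z\sim o}|g_{z\to o}|^2$.

Given $K\ge1$, a vertex is *good* if for every $j$ it has at most $Kc^j$ vertices at distance $j$. Define

$$
(Bg)_{u\to v}=\mathbf 1\{u\text{ good}\}\sum_{z\in\partial u\setminus v}g_{z\to u}.
$$

**Lemma 1.** *A limit state at $\beta$ with deficit at most $D_*$ has the following properties.*

*(a) Given the tree, the colors follow a Gibbs measure at $\beta$.*

*(b) There is $C_1$ such that, for $0<\epsilon<1$, every vertex set with $\mathbb P(S)<\mathrm e^{-C_1/\epsilon}$ satisfies $\mathbb E[\deg_S;S]\le2(1+\epsilon)\mathbb P(S)$.*

*(c) For all $R$ and $\epsilon>0$ there is $D_0>0$ such that, if $D_*\le D_0$, the colored ball of radius $R$ is within total variation distance $\epsilon$ of that of the broadcast process at $\beta$.*

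*(d) If $\beta_e=0$, every covariant field satisfies $\|B^ng\|\le C(n+2)Kc^{(n+1)/2}\|g\|$, with $C=C(q)$.*

*The constants $C_1$ and $D_0$ are uniform in $\beta$ and in bounded ranges of $c$.*

The proof is in Appendix A.

### C. From limit states to the dynamics

**Lemma 2.** *Let $g\ge0$ be continuous on $[\beta_0,\beta_f]$. Suppose that every limit state at $\beta\in[\beta_0,\beta_f]$ with deficit at most $D_*$ has energy density at most $e_0(\beta)+g(\beta)$. If $D^+(\beta_0)+\int_{\beta_0}^{\beta_f}g<D_*$, then*

$$
D^+(\beta_f)\le D^+(\beta_0)+\int_{\beta_0}^{\beta_f}g .
$$

*Proof.* Fix $\epsilon>0$. There is $I_0>0$ such that, for each $\gamma$ and all large $N$, the conditions $I\le I_0$ and $D\le D_*$ imply $e\le e_0+g+\epsilon$ throughout the interval. Otherwise we could extract a limit state contradicting the hypothesis. The energy passes to the limit because degrees are uniformly integrable.

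Take $\gamma\le2I_0/c$. When $I>I_0$, Eq. (5) and $e\le c/2$ give $dD/dt\le0$. Hence $dD/d\beta\le g+\epsilon$ as long as $D\le D_*$. For small $\epsilon$ the level $D_*$ is never reached. Integrate and let $\epsilon\to0$. ∎

## III. Evolution above the dynamical temperature

We first show that annealing accumulates no deficit above $T_d$. This step is in the spirit of [5–7]. We prove it in the form needed here, for this schedule and for unbounded degrees.

Consider a limit state at $\beta\le\beta_0<\beta_d$. By backward martingale convergence, the law of $(\sigma_u,\sigma_v)$ on an edge, given the colors at distance at least $R$ from it, converges as $R\to\infty$. This law is proportional to the product of two cavity marginals and the positive factor $w^{\mathbf 1\{\sigma_u=\sigma_v\}}$. Thus the cavity marginals converge too, to limits $\eta_{u\to v}$.

Let $x_{u\to v}$ be the vector $\ln[1-(1-w)\eta_{u\to v}(a)]$, shifted to have zero sum. It is a covariant field that solves the belief propagation equation

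$$
x_{u\to v}=F\Big(\sum_{z\in\partial u\setminus v}x_{z\to u}\Big),\qquad
F(h)_a=\ln\Big(1-\frac{(1-w)\mathrm e^{h_a}}{\sum_b\mathrm e^{h_b}}\Big)-\text{const}.
$$

With $\theta=\tanh(\beta_0/2)<1$,

$$
|F(h)|\le\min(\beta_0,\theta|h|),\qquad|F(h)-\lambda h|\le C|h|^2 . \tag{6}
$$

The first bound follows from $|F(h)|\le\ln[(\mathrm e^{|h|}+w)/(w\mathrm e^{|h|}+1)]$, whose derivative in $|h|$ is at most $(1-w)/(1+w)$. The second is Taylor's formula.

**Lemma 3.** *Let $\beta_e=0$ and $c\lambda(\beta_0)^2<1$. There is $\delta_0>0$ such that, in every limit state at $\beta\le\beta_0$, the bound $\|x\|^2<\delta_0$ implies $x=0$.*

The proof is in Appendix B.

**Proposition 4.** *For $\beta_e=0$ and $\beta_0<\beta_d(c)$, we have $D^+(\beta_0)=0$.*

*Proof.* By (1), we can choose $R$ so that $Q_R$ is as small as we wish for all $\beta\le\beta_0$. By Lemma 1(a,c), $\mathbb E\|\eta^R-\mathbf 1/q\|_2^2$ is then also small in every limit state of small enough deficit. By Jensen's inequality, the same is true of the martingale limit $\eta^\infty$.

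This limit is proportional to $\mathrm e^{h_o}$, where $h_u=\sum_zx_{z\to u}$. From (6), $|x_{u\to v}|\le\theta(|h_u|+|x_{v\to u}|)$. Adding the reversed inequality gives

$$
|x_{u\to v}|+|x_{v\to u}|\le\frac{\theta}{1-\theta}\,(|h_u|+|h_v|).
$$

Since $|x|\le\beta_0$ and degrees are Poisson, we can thus arrange $\|x\|^2<\delta_0$. Lemma 3 gives $x=0$, so the energy density is $e_0(\beta)$. Apply Lemma 2 with $g=0$. ∎

By the Gibbs variational principle and (A1) below,

$$
\phi-D\le\mathbb E\ln Z/N\le\phi+o(1).
$$

Hence every $\beta<\beta_d$ is above the Kauzmann temperature. Since $\ln Z/N$ is Lipschitz in $\beta$, so is $\beta_d$ when it is finite.

## IV. Evolution below the dynamical temperature

We now make no use of non-reconstruction or of uniqueness of the state. Fix $c_1<c_r$. All constants in this section are uniform in $c\le c_1$.

### A. Rearrangements

To *rearrange* a vertex $u$ of a colored tree, give it a new color $b$, then rearrange each neighbor of color $b$ inside its own branch, and so on. If this process terminates, no monochromatic edge touches the recolored set.

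Let $Y_u\in[1,\infty]$ be the least number of recolored vertices. Let $y_{u\to v}$ be the same quantity with the branch of $v$ removed. Then

$$
y_{u\to v}=1+\min_{b\ne\sigma_u}\sum_{z\in\partial u\setminus v,\ \sigma_z=b}y_{z\to u}, \tag{7}
$$

and $Y_u$ is given by the same formula with $v$ included. In particular $y_{u\to v}\le Y_u$.

In the broadcast process, the number of children of each color $b\ne\sigma_u$ is Poisson with mean $c/(q-1+w)\le c_1/(q-1)$. Adding children can only increase $Y$. So $Y$ is stochastically smaller than in the proper coloring model at $c_1$.

In that model, the probability of having no rearrangement of depth less than $n$ is the $n$th iterate of the map (2), started from $1$. It tends to zero because $c_1<c_r$. Hence there is $M_1$ such that $\mathbb P(Y_o>M_1)<\frac12\mathrm e^{-10C_1}$ in the broadcast process, for all $\beta$ and $c\le c_1$.

The event $\{Y_o>M_1\}$ is local. By Lemma 1(c), there is $D_0\in(0,1)$ such that every limit state with deficit at most $D_0$ satisfies

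$$
\mathbb P(Y_o>M_1)<\mathrm e^{-10C_1}. \tag{8}
$$

### B. Large rearrangements are rare

Condition (8) concerns a single scale. Sparsity extends it to all scales.

**Lemma 5.** *A limit state satisfying (8) has $\mathbb P(Y_o>M)\le C/(M\ln^3M)$ for all integers $M\ge2$.*

*Proof.* We may assume that $M$ is large. Put $W_u=\min(Y_u-1,M)$ and $t_{z\to u}=\min(y_{z\to u},W_u)$.

For each color $b\ne\sigma_u$, the numbers $t_{z\to u}$ of the neighbors of color $b$ sum to at least $W_u$. Divide the amount $W_u$ among these neighbors in proportion to $t_{z\to u}$, and call the shares $A_{z\to u}$. Shares are zero on monochromatic edges and when $W_u=0$. Then

$$
A_{z\to u}\le t_{z\to u},\qquad\sum_zA_{z\to u}=(q-1)W_u\ge2W_u .
$$

We claim that every edge satisfies

$$
A_{u\to v}+A_{v\to u}\le1+\tfrac32\min(W_u,W_v). \tag{9}
$$

Take a bichromatic edge with $W_u\le W_v$. Put $s=\min(y_{u\to v}-1,M)$, so that $s\le W_u$ and $A_{u\to v}\le1+s$. If $W_u=0$ we are done. Otherwise, by (7), the neighbors of $u$ of color $\sigma_v$, other than $v$, have total $t$-weight at least $s$. Therefore

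$$
A_{v\to u}\le\frac{W_u\,t_{v\to u}}{t_{v\to u}+s}\le\frac{W_u^2}{W_u+s}.
$$

The function $s+W_u^2/(W_u+s)$ is convex on $[0,W_u]$, with endpoint values $W_u$ and $3W_u/2$. This proves (9).

Let $m'\ge m\ge M_1$, and write $W=W_o$. Sum the shares at vertices with $W_u>m'$ and apply mass transport and (9). This gives

$$
2\,\mathbb E[W;W>m']\le\big(1+\tfrac32m\big)\mathbb E[d;W>m']+\tfrac34\,\mathbb E\sum_{z\sim o}\big(\min(W_o,W_z)-m\big)_+ .
$$

The last expectation equals $\int_m^\infty\mathbb E[\deg_{S_r};S_r]\,dr$, where $S_r=\{W>r\}$. By (8), Lemma 1(b) applies to each $S_r$ with $\epsilon=1/10$. Hence

$$
2\,\mathbb E[W;W>m']\le3m\,\mathbb E[d;W>m']+1.65\,\mathbb E(W-m)_+ . \tag{10}
$$

Taking $m'=m=M_1$ gives $\mathbb E(W-M_1)_+\le9cM_1$.

Next take $\Delta=\ln M$, $m\le M$ and $m'=30\Delta m$. Splitting according to whether $d\le\Delta$,

$$
3m\,\mathbb E[d;W>m']\le\tfrac1{10}\mathbb E[W;W>m']+3M\,\mathbb E[d;d>\Delta].
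$$

The last term is $O(M^{-2})$ by the Poisson tail. So (10) yields

$$
\mathbb E(W-30\Delta m)_+\le\tfrac78\,\mathbb E(W-m)_++O(M^{-2}).
$$

Starting from $m=M_1$, we can iterate of order $\ln M/\ln\ln M$ times before the threshold exceeds $M/2$. Thus, for some $\kappa>0$,

$$
\tfrac M2\,\mathbb P(W=M)\le C\mathrm e^{-\kappa\ln M/\ln\ln M}\le C'/\ln^3M .
$$

Finally, $Y_o>M$ implies $W=M$. ∎

### C. The energy decays at an integrable rate

**Proposition 6.** *Every limit state at $\beta\ge2$ with deficit at most $D_0$ has energy density at most $C_3/(\beta\ln^2\beta)$.*

*Proof.* Suppose that $o$ lies on a monochromatic edge and $Y_o\le M$. Then some connected set $A\ni o$ with $|A|\le M$ can be recolored so as to lower the energy by at least one. For a fixed $A$, the Gibbs property bounds the probability of this by $q^{|A|}\mathrm e^{-\beta}$.

The expected number of connected sets of size $n$ containing $o$ is $(cn)^{n-1}/n!$. It remains at most exponential in $n$ when weighted by $d$. So, for some $C_2>1$, the energy density is at most

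$$
\mathbb E[d;Y_o>M]+C_2^M\mathrm e^{-\beta}\le(\ln M)\,\mathbb P(Y_o>M)+\mathbb E[d;d>\ln M]+C_2^M\mathrm e^{-\beta}.
$$

For large $\beta$, take $M=\lfloor\beta/(2\ln C_2)\rfloor$ and use Lemma 5. Bounded $\beta$ is covered by enlarging $C_3$. ∎

Choose $\beta_1\ge2$ such that

$$
\int_{\beta_1}^\infty\frac{C_3\,d\beta}{\beta\ln^2\beta}=\frac{C_3}{\ln\beta_1}<D_0 .
$$

**Corollary 7.** *Let $c\le c_1$. If $D^+(\beta_0)=0$ for some $\beta_0\ge\beta_1$, then $e^+(\beta)\le(1+c)/\beta$ for all $\beta\ge\beta_0$.*

*Proof.* Lemma 2 and Proposition 6 give $D^+(\beta)<D_0<1$ for all $\beta\ge\beta_0$. The entropy is at most $N\ln q$, so (4) gives

$$
\beta e\le D+\ln q-\phi(\beta)\le D+\frac c2\ln\frac q{q-1}\le D+c .\qquad∎
$$

Taking $\beta_0=\beta_e$ proves Theorem 2.

## V. Reconstruction starts before rigidity

We now prove Theorem 3. The idea is to replace the probability of being frozen by a continuous quantity that does strictly better under the tree recursion.

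Fix a small $s\le1/(2q)$. For a probability vector $\eta$, write $f_a=1-\eta_a$ and define

$$
\Phi(\eta)=q-\frac{\big(\sum_af_a^{1-s}\big)\big(\sum_af_a^s\big)}{q-1},\qquad
\Psi(\eta)=\sum_{p:\,\eta_p>0}\eta_p\prod_{a\ne p}\Big(1-\frac{\eta_a^s}{\eta_p^s}\Big).
$$

The function $\Phi$ is continuous and at most $q$. It equals $0$ at the uniform vector and $1$ at point masses. We will use that every $f_a$ except the smallest lies in $[\max(\frac12,1-f_{\min}),1]$.

Let the posterior $\eta$ of a child have any permutation-invariant law. Let $\eta'$ be the posterior of the parent, and put $z=\mathbb E\Phi(\eta)$. Until Sec. V C we work at $c=c_r$ and $w=0$. Let $x_*>0$ solve (2) at $c_r$.

### A. The recursion for $\Psi$

Given that the parent has color $p$, the children's posteriors form a Poisson sample from the law $\mathbb E_p$ with density $qf_p/(q-1)$. Moreover $(\eta'_a/\eta'_p)^s$ is the product, over the children, of $g_a=(f_a/f_p)^s$. Averaging over the pairs $a\ne p$ gives

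$$
\mathbb E_p[1-g_a]=\frac z{q-1}.
$$

We have $|1-g_a|\le f_p^{-s}\min(1,s|\ln(f_a/f_p)|)$. For distinct $a,b,p$, the quantity $f_p^{1/2}|\ln(f_a/f_p)\ln(f_b/f_p)|$ is bounded. This is clear unless $f_a$ or $f_b$ is the smallest coordinate, and in that case the other logarithm is at most $2f_{\min}$. Consequently every product of two or more distinct factors $1-g_a$ has $\mathbb E_p$-mean $O(s^2)$.

For any set $A$ of colors other than $p$, the Poisson formula now gives

$$
\mathbb E\Big[\prod_{a\in A}(\eta'_a/\eta'_p)^s\,\Big|\,\text{parent has color }p\Big]
=\exp\Big(-c\,\mathbb E_p\Big[1-\prod_{a\in A}g_a\Big]\Big)=\mathrm e^{-c|A|z/(q-1)}+O(s^2).
$$

By inclusion and exclusion, uniformly in the law of $\eta$,

$$
\mathbb E\Psi(\eta')=\big(1-\mathrm e^{-cz/(q-1)}\big)^{q-1}+O(s^2). \tag{11}
$$

### B. Comparing $\Phi$ with $\Psi$

We claim that, for every $\epsilon>0$ and all small enough $s$,

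$$
\Phi(\eta)\ge\Psi(\eta)-\epsilon s\qquad\text{for all }\eta. \tag{12}
$$

Order the coordinates as $\eta_1\ge\eta_2\ge\cdots$. The terms $p\ge3$ of $\Psi$ are at most $s^2\eta_p^{1-qs}\ln^2\eta_p=O(s^2)$ in absolute value. Fix a small $\epsilon_0<\mathrm e^{-q}$.

*Case $\eta_2\le\epsilon_0$.* The term $p=2$ is nonpositive, so

$$
\Psi\le(1-\eta_2^s)(1-\eta_3^s)+O(s^2).
$$

The bounds $\sum f_a^s\le f_1^s+q-1$ and $\sum f_a^{1-s}\le q-1+Cs\sqrt{f_1}$ give $\Phi\ge1-f_1^s-Cs\sqrt{\epsilon_0}$. Since $f_1\le\eta_2+q\eta_3$, concavity gives $f_1^s\le\eta_2^s+sq\,\eta_3^s$. Therefore

$$
\Phi-\Psi\ge\eta_3^s\,(1-\epsilon_0^s-sq)-Cs\sqrt{\epsilon_0}-O(s^2).
$$

The bracket is positive for small $s$. This proves (12) in this case if $\epsilon_0$ is small enough.

*Case $\eta_2>\epsilon_0$.* All $f_a$ exceed $\epsilon_0$, and we may expand uniformly in $s$:

$$
\Phi=s\Gamma+O(s^2),\qquad\Psi=s\,\Gamma_2\prod_{a\ge3}(1-\eta_a^s)+O(s^2), \tag{13}
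$$

where

$$
\Gamma=\frac q{q-1}\sum_a\Big(f_a-\frac{q-1}q\Big)\ln f_a,\qquad\Gamma_2=(\eta_1-\eta_2)\ln\frac{\eta_1}{\eta_2}.
$$

Both are nonnegative, and $\Gamma$ vanishes only at the uniform vector. When $\eta_3=0$, direct substitution gives

$$
\Gamma-\Gamma_2=-\frac{q-2}{q-1}\,(\eta_1\ln\eta_1+\eta_2\ln\eta_2)\ge0 .
$$

By continuity, $\Gamma\ge\Gamma_2-\epsilon/2$ when $\eta_3$ is below some $\epsilon_1>0$. When $\eta_3\ge\epsilon_1$, the product in (13) is $O(s)$, so $\Psi=O(s^2)$. This completes the proof of (12).

### C. A strict gain

At $\eta^*=(1,\dots,1,0)/(q-1)$ we have $\Gamma>0$ and $\Gamma_2=0$. By (13), $\Phi-\Psi\ge s\Gamma(\eta^*)/3$ on a fixed neighborhood of $\eta^*$ and its permutations, for small $s$. If the parent has exactly one child, then $\eta'=f/(q-1)$. This lies in the neighborhood when $f_{\min}\le\epsilon_2$, for a fixed $\epsilon_2>0$.

Suppose that $z\ge x_*$. Since $\Phi\le q$, and $\Phi=O(s)$ when $f_{\min}>\epsilon_2$, we have $\mathbb P(f_{\min}\le\epsilon_2)\ge x_*/(2q)$. So the neighborhood is hit with probability bounded below. Combining this with (11) and (12),

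$$
\mathbb E\Phi(\eta')\ge x_*+\kappa s-\epsilon s-O(s^2),
$$

where $\kappa>0$ depends only on $q$. Take $\epsilon=\kappa/4$ and fix $s$ small. Then $z\ge x_*$ implies $\mathbb E\Phi(\eta')\ge x_*+\kappa s/2$.

For general $(c,w)$,

$$
\mathbb E\Phi(\eta')=\sum_{k\ge0}\frac{\mathrm e^{-c}c^k}{k!}\,\frac{q^{k-1}}{(q-1+w)^k}\,\mathbb E\Big[\|v\|_1\,\Phi\Big(\frac v{\|v\|_1}\Big)\Big],\qquad v_a=\prod_{i=1}^k\big(1-(1-w)\eta^i_a\big),
$$

with independent copies $\eta^i$ of $\eta$. This is jointly continuous in $c$, in $w\in[0,1]$, and in the law of $\eta$, which ranges over a compact set. Hence there are $c<c_r$ and $w>0$ at which $z\ge x_*$ still implies $\mathbb E\Phi(\eta')\ge x_*$.

Starting from $\mathbb E\Phi(\eta^0)=1$, we obtain $\mathbb E\Phi(\eta^R)\ge x_*$ for all $R$. Reconstruction is thus possible at this $c<c_r$ and a positive temperature. Theorem 3 follows. ∎

## VI. Application: the canyon phase

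We can now prove Theorem 1. By Theorem 3, choose $c_1\in(c_d,c_r)$, and let $\beta_1$ be as in Corollary 7. Put

$$
\chi=\frac{\lambda(\beta_1+1)}{\lambda(\beta_1+2)}<1,\qquad\varepsilon_q=\min(c_1,\,c_d/\chi)-c_d>0 .
$$

Let $1<c<c_d+\varepsilon_q$. Since $c\chi<c_d$, reconstruction is impossible at $(c\chi,\beta_1+2)$. By (1) it is impossible at $(c,\beta_1+1)$, so $\beta_d(c)>\beta_1$.

For annealing from a random coloring, Proposition 4 gives $D^+(\beta_1)=0$. Corollary 7 then gives (3) for all $\beta\ge\beta_1$.

If $c>c_d$, then $\beta_d(c)$ is finite, exceeds $\beta_1$, and is above the Kauzmann temperature by Sec. III. Theorem 2 therefore applies to $\beta_e=\beta_d(c)$. ∎

## VII. Conclusions and discussion

We have shown that the canyon-dominated phase proposed in [1] exists for every number of colors. For $c_d<c<c_d+\varepsilon_q$, annealing passes through a dynamical transition at positive temperature and still ends at zero energy density. Equilibrium is used only down to a temperature above $T_d$. From there on, it is enough that large rearrangements are rare.

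The result has three limitations. It concerns the energy density, so it allows $o(N)$ monochromatic edges. The width $\varepsilon_q$ is not explicit, and we do not locate $c_{cv}$. Finally, the other inequality proposed in [1], $c_{cv}\le c_r$, is not proved here.

## Appendix A: Properties of limit states

**Proof of (a).** By Pinsker's inequality, the average over $i$ of $\mathbb E\|\mu-P_i\mu\|_{TV}^2$ is at most $I$. A limit state is therefore invariant under heat-bath resampling of the root and, by mass transport, of any vertex. All weights are positive, so these single-site conditional laws determine those of every finite set.

**Proof of (c).** Let $n_a$ be the fraction of vertices of color $a$. Since $\sum_an_a^2\ge1/q$,

$$
\mathbb EZ=\sum_\sigma\Big(1-(1-w)\sum_an_a^2\Big)^{\lfloor cN/2\rfloor}\le2\,\mathrm e^{N\phi}. \tag{A1}
$$

Define the planted law $\mathbb P^*(G,\sigma)=\mathbb P(G)\,\mathrm e^{-\beta\mathcal H(\sigma)}/\mathbb EZ$. By (4) and (A1), the relative entropy of the law of $(G,\sigma_t)$ with respect to $\mathbb P^*$ is at most $ND+\ln2$.

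Under $\mathbb P^*$, the weight of $\sigma$ is largest for balanced colorings. So the fractions $n_a$ concentrate exponentially at $1/q$. Given $\sigma$, the edges are independent, and for balanced $\sigma$ the local limit is the broadcast process.

Fix a finite colored rooted tree, and count the vertices whose ball of radius $R$ is isomorphic to it. Here a ball consists of the edges with an endpoint at distance less than $R$. Changing one edge changes the count by a bounded amount. By the bounded differences inequality, the event $\mathcal E$ that its frequency differs from the broadcast value by more than $\epsilon'$ has $\mathbb P^*(\mathcal E)\le\mathrm e^{-\kappa N}$. The constant $\kappa>0$ is uniform in $w\in[0,1]$ and in bounded $c$.

The entropy inequality now bounds the probability of $\mathcal E$ for the dynamics by $D/\kappa+o(1)$. Finitely many ball types carry all but an arbitrarily small part of the mass, and (c) follows.

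**Proof of (b).** The preceding bound shows that local frequencies converge in probability at time zero. The expected number of time-ordered paths of $R$ updates reaching a given vertex by time $t$ is at most $(ct)^R/R!$. So a color at time $t$ is approximately a local function of the initial colors and of independent update marks. Local frequencies therefore converge in probability at all fixed times.

For $ec\,n<N$, the probability that some $n$ vertices span at least $(1+\epsilon)n$ edges is at most

$$
(\mathrm eN/n)^n(\mathrm ec\,n/N)^{(1+\epsilon)n}\le\big[\mathrm e^3c^2(n/N)^\epsilon\big]^n .
$$

Take $\mathrm e^{C_1}\ge2\mathrm e^3c^2$. The sum over $1\le n\le\mathrm e^{-C_1/\epsilon}N$ then tends to zero. This proves (b) for locally defined sets under each $\nu_k$. It extends to limits and to measurable sets by approximation, since the degree is integrable.

**Proof of (d).** We use the Euclidean norm on $\mathbb R^q$, which changes only the constant.

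First consider $B^n$ on $\ell^2$ of the directed edges of a fixed rooted tree. Its entries are indicators of non-backtracking paths with $n+2$ vertices whose $n$ interior vertices are good. Split $B^n$ into $n+2$ matrices according to the position along the path of the vertex closest to the root.

If that vertex is interior, the matrix is a direct sum of blocks, one for each such vertex. In each block, the number of rows times the number of columns is at most $K^2c^{n+1}$. If it is an endpoint, the blocks are single rows or columns of length at most $Kc^n$. Hence

$$
\|B^n\|_{\ell^2\to\ell^2}\le(n+2)Kc^{(n+1)/2}. \tag{A2}
$$

This uses goodness only for $j\le n+1$, so it also holds when goodness is tested up to any finite radius $j_0\ge n+1$.

Now let $g$ be a local covariant field, evaluated on $(G,\sigma_t)$, with $\beta_e=0$. Given $G$, it is a function of independent vertex labels, namely the initial colors and the update marks. Its conditional mean is zero by color symmetry.

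Replace $g$ on each edge by its conditional expectation given the labels within distance $R$. The $L^2$ error tends to zero as $R\to\infty$, uniformly in large $N$. Set $g=0$ on the $o(N)$ edges having a cycle within distance $3R+n+2$.

In the Efron–Stein decomposition $g=\sum_{A\ne\emptyset}g_A$, each $g_A$ is supported in a ball whose $(n+1)$-neighborhood is a tree. The operator $B$ depends only on $G$, so the fields $B^ng_A$ are orthogonal, as are the $g_A$. Applying (A2) to each term and summing proves (d) under $\nu_k$, for local $g$ and finite $j_0$.

The inequality passes to the limit state. Finally let $j_0\to\infty$, and approximate a general covariant field by its conditional expectations on finite balls. ∎

## Appendix B: Isolation of the paramagnetic fixed point

We prove Lemma 3. Suppose that $\delta=\|x\|^2>0$ is small, and set

$$
\ell=\ln(1/\delta),\qquad K=\delta^{-\tau},\qquad L=\lceil\xi\ell\rceil,\qquad\xi=\min\Big(\frac1{4\ln c},\frac1{100C_1}\Big).
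$$

The constant $\tau>0$ will be chosen small, and then $\delta$ small in terms of $\tau$. Constants $C$ do not depend on $\tau$ or $\delta$.

By Lemma 1(d) and $c\lambda(\beta_0)^2<1$, there is $\rho<1$ such that

$$
\|(\lambda B)^ng\|\le CK\rho^n\|g\| . \tag{B1}
$$

The Galton–Watson martingale is bounded in every $L^p$. By Doob's inequality, the root fails to be good with probability at most $\delta^{10}$. Mass transport and the Cauchy–Schwarz inequality then give, for any vertex set $S$,

$$
\mathbb P(\operatorname{dist}(o,S)\le n)\le Cc^n\big(K\,\mathbb P(S)+\delta^5\big). \tag{B2}
$$

The edge $u\to v$ has *tail* $u$ and *head* $v$. Its *predecessors* are the edges $z\to u$ with $z\ne v$.

### 1. The linear regime

Call an edge *loud* if $|x|>K^{-4}$ on it or its tail is not good. For $n\ge1$, call an edge *$n$-calm* if its tail is good and no edge between $1$ and $n$ steps upstream is loud. Every edge is $0$-calm. The predecessors of an $n$-calm edge are $(n-1)$-calm.

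Put $\zeta=x-\lambda Bx$. Let $x^{(n)}$ and $\zeta^{(n)}$ be the restrictions of $x$ and $\zeta$ to $n$-calm edges. All these fields are covariant. A good vertex has degree at most $Kc$, so (6) gives

$$
\|\zeta^{(n)}\|\le CK^{-2}\|x^{(n-1)}\| .
$$

On $n$-calm edges, $x=(\lambda B)^nx+\sum_{j<n}(\lambda B)^j\zeta^{(n-j)}$. By (B1) and the discrete Gronwall inequality,

$$
\|x^{(n)}\|\le CK(\rho+C/K)^n\sqrt\delta\le CK\rho_1^n\sqrt\delta, \tag{B3}
$$

where $\rho_1=(1+\rho)/2$.

Let $S$ consist of the heads of loud edges and the vertices that are not good. Every edge that is not $1$-calm has its tail in $S$. Hence $\|\zeta-\zeta^{(1)}\|^2\le CK^3\mathbb P(S)+C\delta^5$.

Since $x=\sum_{j\ge0}(\lambda B)^j\zeta$, we also have

$$
\|x\|\le CK\|\zeta\|\le CK^{-1}\|x\|+CK\|\zeta-\zeta^{(1)}\| .
$$

This gives the lower bound below, and Markov's inequality gives the upper bound:

$$
\frac{\delta}{CK^5}\le\mathbb P(S)\le2K^8\delta . \tag{B4}
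$$

Call a vertex *bad* if it is not good, or if it is the head of an $L$-calm edge with $|x|>K^{-6}$. By (B3), the density $p$ of bad vertices satisfies

$$
p\le CK^{14}\delta^{1+\kappa},\qquad\kappa=\min\big(1,\,2\xi\ln(1/\rho_1)\big)>0. \tag{B5}
$$

We will show that $\mathbb P(S)$ cannot be much larger than $p$, contradicting (B4).

### 2. The core

Let $U$ be the set of vertices within distance $L$ of $S$. By (B2) and (B4), $\mathbb P(U)<\sqrt\delta$ for small $\tau$.

Call an edge $u\to v$ with $v\in U$ *dead* if the component of $u$ in $U\setminus\{v\}$ is finite and has no bad vertex. This includes the case $u\notin U$. Call it *live* otherwise.

*A dead edge whose head is not bad is $L$-calm and has $|x|\le K^{-6}$.* If $u\notin U$, it is $L$-calm by the definition of $U$. Otherwise $u$ is not bad and all predecessors are dead, so it is $L$-calm by induction on the size of the component. In both cases the bound on $|x|$ holds because the head is not bad.

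Let the *core* $\mathcal C$ consist of the vertices of $U$ that are bad or have at least two live incoming edges. For $u,v\in U$, the edge $u\to v$ is live exactly when $u$ is bad or the edge has a live predecessor. Two facts follow.

- At a core vertex, the live incoming edges are exactly those coming from its neighbors in the core.
- A path in $U$ between two core vertices lies in the core.

Let $\mathcal J$ be the set of *junctions*, the core vertices that are bad or have $\deg_{\mathcal C}\ge3$. All other core vertices have $\deg_{\mathcal C}=2$.

### 3. Every vertex of $S$ is near a junction

Let $r$ be the least positive integer with $\theta^r\beta_0\le K^{-4}/8$. Then $c^r\le K^C$, and $r+1\le L$ for small $\tau$.

Suppose that $v\in S$ has no junction within distance $r+1$. Then $v$ is the head of an edge with $|x|>K^{-4}$, and this edge is live.

At each depth up to $r$, at most two live edges lie upstream of it. Indeed, if an edge has two live predecessors, its tail is in the core. From there on, both branches run along core vertices of degree two and cannot split again.

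Each of these live edges at depth less than $r$ has at most $Kc$ dead predecessors, on which $|x|\le K^{-6}$. Iterating (6) bounds $|x|$ on the original edge by

$$
2\theta^r\beta_0+\frac{2cK^{-5}}{1-\theta}<K^{-4},
$$

a contradiction. Thus every vertex of $S$ is within distance $r+1$ of $\mathcal J$, and (B2) gives

$$
\mathbb P(S)\le K^C\big(\mathbb P(\mathcal J)+\delta^5\big). \tag{B6}
$$

### 4. Junctions are rare

By the last two subsections, every core vertex is joined to a junction by a path in the core of length at most $2L$. Put $\Lambda=\mathbb E[\deg_{\mathcal C};\mathcal J]$.

Let each core vertex outside $\mathcal J$ send unit mass to its nearest junctions in the core, splitting ties equally. A junction receives at most $2L\deg_{\mathcal C}$. Therefore

$$
\mathbb P(\mathcal C)\le\mathbb P(\mathcal J)+2L\Lambda,\qquad\mathbb P(\mathcal J)\le\Lambda/3+p .
$$

Since $\mathbb P(\mathcal C)<\sqrt\delta$, Lemma 1(b) applies with $\epsilon=2C_1/\ell$. It gives

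$$
\frac\Lambda3-2p\le\mathbb E[\deg_{\mathcal C}-2;\mathcal C]\le\frac{4C_1}{\ell}\Big(\frac\Lambda3+p+2L\Lambda\Big).
$$

By the choice of $\xi$, the right side is at most $\Lambda/8+p/2$ for small $\delta$. Hence $\Lambda\le12p$ and $\mathbb P(\mathcal J)\le5p$.

Now (B5) and (B6) give $\mathbb P(S)\le K^C\delta^{1+\kappa}$. Choose $\tau$ with $(C+5)\tau<\kappa$. For small $\delta$ this contradicts (B4), which proves Lemma 3. ∎
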